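\documentclass{article}

\usepackage{hyperref}
\usepackage[totalheight=21.8 true cm, totalwidth=15 true cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}

\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\Conn}{\operatorname{Conn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
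\newcommand{\Z}{\mathbb{Z}}
\newcommand{\f}{\phi}
\newcommand{\de}{\delta}

\title{Differential fundamental groups determine affine varieties and function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth affine variety of dimension at least two over an algebraically closed field of characteristic zero is determined, as a scheme, by the proalgebraic group attached to its category of integrable connections. The maximal trigonalizable quotient of this group already suffices. The same holds for function fields and their absolute differential Galois groups, in contrast with the one-variable case, where the group is free. We also prove a version for homomorphisms with image of finite index and a version over arbitrary fields of constants of characteristic zero.
\end{abstract}

\section*{Introduction}

The absolute differential Galois group of a function field governs all linear differential equations over that field. How much does it know about the field itself? Let $k$ be an algebraically closed field of characteristic zero. For one-variable function fields over $k$ it knows nothing: according to Matzat's conjecture, it is always the free proalgebraic group on a set of cardinality $|k|$. For $k$ of infinite transcendence degree, this was proved for $k(x)$ in \cite{BHHW1,BHHW2} and for all one-variable function fields in \cite{Wib21}. Feng and Wibmer settled the general case in \cite{FW}. Regular singular equations forget most of the geometry in every dimension. Over $\C$ they only see the topological fundamental group (\cite{Del}), and for a punctured projective line over a countable $k$ their group is again free (\cite{BW}).

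We show that the opposite happens once there are two variables and irregular singularities are allowed. For a smooth variety $X$ over $k$, let $\pi(X)$ be the \emph{differential fundamental group} of $X$, the tannakian group of the category of all vector bundles on $X$ with an integrable connection. Let $\pi^\tr(X)$ be its maximal trigonalizable quotient, which only involves equations that can be solved by integrals and exponentials of integrals. We also allow $X$ to be the spectrum of a function field $K$. Then $\pi(X)$ is the absolute differential Galois group of $K$ with respect to all its $k$-derivations. For $f\in\cO(X)$, the connection $d+df$ defines a character $E(f)$ of $\pi^\tr(X)$.

\begin{theoA}[Theorem \ref{theo: isom}]
Let $X$ and $Y$ be smooth affine varieties over $k$ with $\dim X\geq 2$. If $\pi(X)\cong\pi(Y)$, or merely $\pi^\tr(X)\cong\pi^\tr(Y)$, then $X$ and $Y$ are isomorphic schemes. More precisely, for every isomorphism $\psi\colon\pi^\tr(Y)\to\pi^\tr(X)$ there are a unique ring isomorphism $\alpha\colon\cO(X)\to\cO(Y)$ with $\alpha(k)=k$ and a unique $c\in k^\times$ such that
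\[
E(f)\circ\psi=E(c\,\alpha(f))\quad\text{for all } f\in\cO(X).
\]
The same holds for function fields of transcendence degree at least two.
\end{theoA}

No hyperbolicity or other topological assumption is made. For example, $\A^n$ with $n\geq2$ is characterized among smooth affine varieties by its differential fundamental group. Thus this group distinguishes the affine plane from Ramanujam's contractible surface (\cite{Ram}), although neither carries a non-trivial regular singular connection. We do not assert that $\alpha$ is $k$-linear, nor that the pair $(\alpha,c)$ determines $\psi$. Over a number field, however, we do obtain $k$-linearity: two geometrically connected smooth affine varieties of dimension at least two are isomorphic over that field if and only if their categories of connections are equivalent as linear tensor categories (Corollary \ref{cor: constants}).

Theorem A is deduced from a statement about homomorphisms.

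\begin{theoB}[Theorem \ref{theo: hom}]
Let $X$ and $Y$ both be smooth varieties over $k$ or both be spectra of function fields over $k$. Let $\psi\colon\pi^\tr(Y)\to\pi^\tr(X)$ be a homomorphism whose image has finite index. Assume that the characters $E(f)\circ\psi$, $f\in\cO(X)$, do not all come from a single subfield of $k(Y)$ of transcendence degree at most one. Then there are a unique injective ring homomorphism $\alpha\colon\cO(X)\to\cO(Y)$ with $\alpha(k)\subseteq k$ and a unique $c\in k^\times$ such that $E(f)\circ\psi=E(c\,\alpha(f))$ for all $f\in\cO(X)$.
\end{theoB}

The assumption cannot be dropped, precisely because Matzat's conjecture is true. The free proalgebraic group on $|k|$ generators maps onto every proalgebraic group of rank at most $|k|$ (\cite{Wib20}). So $\pi(k(x))$ maps onto the absolute differential Galois group of every function field over $k$.

The classical model for these results is Bogomolov's program, developed by Bogomolov, Tschinkel and Pop, to recover a function field from a small quotient of its absolute Galois group (see \cite{BT12,Pop}). A proof of the Bogomolov--Pop conjecture over all algebraically closed fields is given in the recent preprint \cite{OAI}. The absolute Galois group of $K$ is the group of components of $\pi(K)$, so \cite{OAI} also implies that the full group $\pi(K)$ determines $K$. It does not give our other statements: the group of components of $\pi^\tr(K)$ is abelian, and in characteristic zero the \'etale fundamental group of an affine variety is often trivial. We do not use \cite{OAI}. That wild ramification in positive characteristic, the traditional analog of irregularity, carries geometric information was shown by Tamagawa \cite{Tam} and Achinger \cite{Ach}.

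From Bogomolov's program we borrow the plan of first recognizing the subfields of transcendence degree one, and then recovering the field from an abelian group equipped with the relation of algebraic dependence. For the multiplicative group, this second task is carried out in \cite{BT09,CaPi}; see also \cite{Top}. We work with the additive group. The proof has two parts:
\begin{enumerate}
\item We show that for non-constant $f$, the characters $E(p(f))\circ\psi$ with $p\in k[t]$ all come from one curve. The curve is supplied by a theorem of Loray, Pereira and Touzet \cite{LPT}. That it does not depend on $p$ follows from a lifting criterion for extension classes.
\item We show that an additive map with this property takes its values in exact differentials and satisfies a Leibniz rule. The ring homomorphism $\alpha$ can be read off from this rule.
\end{enumerate}

Section 1 contains the lifting criterion and Section 2 the study of additive maps. In Section 3 we combine the two, and then treat finite covers and arbitrary fields of constants.

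\section{Connections that come from curves}

\subsection{Notation and de Rham cohomology}

We fix an algebraically closed field $k$ of characteristic zero. A \emph{variety} is a smooth, connected, separated scheme of finite type over $k$, and a \emph{function field} is a finitely generated field extension of $k$. We write $L$ in place of $\operatorname{Spec}L$. If $X$ is a variety or a function field, a \emph{connection} on $X$ is a vector bundle with an integrable $k$-linear connection, with no condition at infinity. Connections form a neutral tannakian category $\Conn(X)$ with unit object $\one$ and group $\pi(X)$. The iterated extensions of connections of rank one form the subcategory $\Conn^\tr(X)$, with group $\pi^\tr(X)$. Tensor functors are understood to be symmetric.

We write $H^i(X,V)$ for the de Rham cohomology of a connection $V$, so that $H^1(X,V)=\operatorname{Ext}^1(\one,V)$. The following facts are standard. For the Gysin sequence and for finiteness, see \cite[Sections 1.7 and 3.2]{HTT}. Let $Y$ be a variety with function field $L$.

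\begin{itemize}
\item[(F1)] The restriction functor $\Conn(Y)\to\Conn(L)$ is fully faithful.
\item[(F2)] For $V\in\Conn(Y)$ there is an exact sequence, functorial in $V$,
\[
0\to H^1(Y,V)\to H^1(L,V)\xrightarrow{\ (\res_D)\ }\bigoplus_D H^0(k(D),V|_D),
\]
where $D$ runs through the prime divisors of $Y$. Suppose that $Y$ maps rationally to a curve, that $D$ lies over the point $a$ with ramification index $m$, and that $V$ is pulled back from a neighborhood of $a$. Then $\res_D(e)=m\res_a(e)$ for all classes $e$ pulled back from the function field of the curve.
\item[(F3)] The de Rham cohomology of a connection on a smooth scheme of finite type over any field of characteristic zero is finite dimensional.
\item[(F4)] If $C$ is an affine curve, then $H^2(C,V)=0$ for all $V$. If $C$ is a projective curve, then $H^2(C,V)$ is dual to $H^0(C,V^\vee)$.
\end{itemize}

Let $P(X)$ be the group of isomorphism classes of connections of rank one, written \emph{additively}. It is the character group of $\pi(X)$ and of $\pi^\tr(X)$. By (F1) we have $P(Y)\subseteq P(L)$. The group $P(L)$ is the group of closed forms in $\Omega_L=\Omega^1_{L/k}$ modulo $\dlog L^\times$, the class $[\omega]$ corresponding to $d+\omega$. The space $H^1(L,[\omega])$ consists of the forms $\eta$ with $d\eta+\omega\wedge\eta=0$, modulo the forms $du+u\omega$ with $u\in L$. For a divisorial valuation $v$ of $L$, the residue of closed forms induces a homomorphism $\res_v\colon P(L)\to k/\Z$.

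For $f\in\cO(X)$ we let $E(f)\in P(X)$ be the class of $d+df$. Along a pole of $f$, the form $df$ has a pole of order at least two, whereas forms $\dlog u$ have only simple poles. Therefore $E(f)$ has infinite order if $f\notin k$. For the same reason, if $g\in L$ and $E(g)\in P(Y)$, then $g\in\cO(Y)$.

\begin{lemma}\label{lemma: field extension}
Let $L\subseteq L'$ be function fields. Then $H^1(L,\chi)\to H^1(L',\chi)$ is injective for every $\chi\in P(L)$, and the kernel of $P(L)\to P(L')$ is a torsion group.
\end{lemma}
\begin{proof}
Let $\omega,\eta\in\Omega_L$, and let $u\in L'$ satisfy $du+u\omega=\eta$ or $\dlog u=\omega$. Then $u$ is killed by all derivations of $L'/L$, so it is algebraic over $L$, say of degree $N$. In the first case, $\frac1N\operatorname{Tr}(u)\in L$ solves the same equation. In the second case, the norm of $u$ has logarithmic derivative $N\omega$.
\end{proof}

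\subsection{Pencils}

A \emph{pencil} in a function field $L$ is a subfield $L_1$ of transcendence degree one over $k$ that is algebraically closed in $L$. We denote its smooth projective curve by $C_1$. Every element of $L\smallsetminus k$ lies in a unique pencil. If $L_1\neq L_2$ are pencils, then they are algebraically independent and $L_1\cap L_2=k$. Moreover, $\omega_1\wedge\omega_2\neq0$ for all non-zero $\omega_i\in\Omega_{L_i}$. A connection on $L$ \emph{comes from} $L_1$ if it is isomorphic to $L\otimes_{L_1}V_1$ for some $V_1\in\Conn(L_1)$.

\begin{lemma}\label{lemma: descent}
For a pencil $L_1$ in $L$, the functor $\Conn(L_1)\to\Conn(L)$ is fully faithful and its essential image is closed under subquotients. In particular, $P(L_1)\subseteq P(L)$.
\end{lemma}
\begin{proof}
The field of constants of $\mathcal D=\operatorname{Der}(L/L_1)$ is $L_1$. Hence the subspace of $L\otimes_{L_1}V_1$ killed by $\mathcal D$ is $V_1$, which gives full faithfulness. A basis in reduced echelon form of a $\mathcal D$-stable subspace $W$ of $L\otimes_{L_1}V_1$ is killed by $\mathcal D$. So $W=L\otimes_{L_1}(W\cap V_1)$. If $W$ is a subconnection, then so is $W\cap V_1$.
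\end{proof}

\begin{lemma}\label{lemma: two pencils}
Let $L_1\neq L_2$ be pencils in $L$.
\begin{enumerate}
\item Over every point $a$ of $C_1$ there lies a divisorial valuation of $L$ that is trivial on $L_2$.
\item The group $P(L_1)\cap P(L_2)$ is torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take a non-constant $x\in L_1$ whose only pole is $a$, and a non-constant $y\in L_2$. Complete $x,y$ to a transcendence basis of $L$ and extend the valuation $-\deg_x$ to $L$.

For (ii), let $\omega_i\in\Omega_{L_i}$ satisfy $\omega_1-\omega_2=\dlog u$. Then $u$ is algebraic over $L_1L_2=k(C_1\times C_2)$, say of degree $N$, and its norm $u'$ satisfies $\dlog u'=N(\omega_1-\omega_2)$. Restricting to $C_1\times\{b\}$ for a general point $b$, we obtain $N[\omega_1]=0$.
\end{proof}

If a divisorial valuation $v$ of $L$ is trivial on $L_1$, then $\res_v$ vanishes on $P(L_1)$. Otherwise $v$ lies over a point $a$ of $C_1$, with some ramification index $m\geq1$, and $\res_v=m\res_a$ on $P(L_1)$.

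\subsection{Affine extensions}

\begin{defi}
An \emph{affine extension} on $X$ is a non-split extension of connections
\[
0\to\chi\to M\to\one\to0
\]
in which $\chi$ has rank one and is of infinite order in $P(X)$.
\end{defi}

By (F1), an affine extension on a variety restricts to an affine extension on its function field.

\begin{lemma}\label{lemma: uniserial}
Let $M$ be an affine extension on $L$ and let $L'\supseteq L$ be a function field. Then $M_{L'}$ is an affine extension. The subconnections of $\Sym^nM_{L'}$ form a chain, and the composition factors are, from bottom to top, $n\chi,(n-1)\chi,\ldots,\chi,\one$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lemma: field extension}. The Galois group of $M_{L'}$ is thus a closed subgroup of $\mathbb G_a\rtimes\mathbb G_m$ that maps onto $\mathbb G_m$ and has no fixed point on the affine line. So it is the whole group. The subgroup $\mathbb G_a$ acts on the $n$-th symmetric power through a single Jordan block.
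\end{proof}

The main external result that we need is \cite[Theorem E]{LPT}, which builds on \cite{CoPe} in the reducible case. We state it in birational terms and omit the further information that it gives in case (iii).

\begin{theo}[Loray--Pereira--Touzet]\label{theo: LPT}
Let $L$ be a function field over $\C$ and let $V$ be a connection on $L$ of rank two with trivial determinant. Then at least one of the following holds.
\begin{enumerate}
\item Over a finite extension of $L$, a twist of $V$ by a connection of rank one has connection matrix
$\left(\begin{smallmatrix}\omega&0\\0&-\omega\end{smallmatrix}\right)$ or
$\left(\begin{smallmatrix}0&\omega\\0&0\end{smallmatrix}\right)$, with $\omega$ a closed form.
\item A twist of $V$ by a connection of rank one is pulled back from a curve.
\item The connection $V$ is regular singular and its monodromy is Zariski dense in $\operatorname{SL}_2$.
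\end{enumerate}
\end{theo}

\begin{cor}\label{cor: affine from pencil}
Every affine extension $M$ on a function field $L$ over $k$ comes from a unique pencil $L_1$. If $\chi$ is its subconnection of rank one, then $\chi\in P(L_1)$ and the class of $M$ lies in $H^1(L_1,\chi)$.
\end{cor}
\begin{proof}
By Lemmas \ref{lemma: descent} and \ref{lemma: two pencils} (ii), only the existence of $L_1$ needs proof. Write $\chi=[\omega]$. First let $k=\C$, and apply Theorem \ref{theo: LPT} to $M\otimes[-\omega/2]$. Case (i) is excluded by Lemma \ref{lemma: uniserial}, and case (iii) is excluded because $M$ is reducible. So $M^\vee\otimes M$ comes from a pencil. The inclusion $\one\subseteq M^\vee$ embeds $M$ into $M^\vee\otimes M$. Hence $M$ comes from the same pencil by Lemma \ref{lemma: descent}.

For general $k$, the extension $M$ is defined over a function field $L_0$ over a countable algebraically closed subfield $k_0$ of $k$, with $L=\operatorname{Frac}(k\otimes_{k_0}L_0)$. Embed $k_0$ into $\C$ and set $L_\C=\operatorname{Frac}(\C\otimes_{k_0}L_0)$. A finite system of algebraic differential equations and inequations over $L_0$ that is solvable in $L_\C$ is solvable in $L_0$, by specializing the finitely many constants that occur in a solution. This shows, first, that $M$ defines an affine extension on $L_\C$. By the complex case, there are a $t\in L_\C$ with $dt\neq0$ and a gauge transformation that carries the connection matrix to $B\,dt$, where all entries $b$ of $B$ satisfy $db\wedge dt=0$. Specializing, we find such data over $L_0\subseteq L$. Then $M$ comes from the pencil containing $t$.
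\end{proof}

\subsection{A lifting criterion}

We now compare a given character with the pencil of an affine extension, using only the tensor category.

\begin{defi}
Let $M$ be an affine extension on $X$ and let $\chi\in P(X)$. A class $e\in H^1(X,\chi)$ \emph{lifts along $M$} if, for every $n\geq1$, it lies in the image of the map
\[
H^1(X,\Sym^nM\otimes\chi)\to H^1(X,\chi)
\]
induced by $M\to\one$.
\end{defi}

On an affine curve, and on a one-variable function field, every class lifts along every affine extension, because $H^2$ vanishes. The following is a converse.

\begin{prop}\label{prop: criterion}
Let $M$ be an affine extension on $L$ that comes from the pencil $L_1$, and let $\chi\in P(L)$. If a non-zero class $e\in H^1(L,\chi)$ lifts along $M$, then $\chi\in P(L_1)$.
\end{prop}
\begin{proof}
Suppose that $\chi\notin P(L_1)$. Choose an affine variety $U$ with function field $L$ and a smooth morphism from $U$ to an affine open subset $C$ of $C_1$ with the following properties: the extension $M$ is defined on $C$, the connection $\chi$ is defined on $U$, and $\Omega^1_U$ has a basis $dt_1,\ldots,dt_r$ with $t_1\in\cO(C)$. Let $R=\cO(U)\otimes_{\cO(C)}L_1$ be the coordinate ring of the generic fibre. We write $H^1(R,-)$ for the de Rham cohomology of $R$ over $k$. Set $S_n=\Sym^nM$ and let $Q_n$ be the quotient of $S_n$ by its subconnection of rank one. Then $Q_n$ has rank $n$. By Lemma \ref{lemma: uniserial}, every non-zero subconnection of $Q_n^\vee$ over $L_1$ contains $\one\subseteq Q_n^\vee$.

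Let $e_n\in H^1(L,S_n\otimes\chi)$ be a lift of $e$ and let $\bar e_n$ be its image in $H^1(L,Q_n\otimes\chi)$. Let $D$ be a prime divisor of $U$ that dominates $C$. Then $L_1\subseteq k(D)$. By Lemma \ref{lemma: uniserial}, the connection $S_n\otimes\chi$ has only one subconnection of rank one over $k(D)$. The horizontal section $\res_D(e_n)$ lies in this subconnection, and so $\res_D(\bar e_n)=0$. Thus $\bar e_n$ has residues only along components of finitely many fibres of $U\to C$. By (F2), it is the image of a class $e_n'\in H^1(R,Q_n\otimes\chi)$.

Let $\partial_1,\ldots,\partial_r$ be the derivations dual to $dt_1,\ldots,dt_r$, and let $\nabla_i$ denote the action of $\partial_i$ on a connection. Let $\cH$ be the first de Rham cohomology of $\chi$ on $R$ \emph{relative to} $L_1$. Its elements are represented by tuples $(v_2,\ldots,v_r)$ of sections with $\nabla_iv_j=\nabla_jv_i$. By (F3), $\cH$ is finite dimensional over $L_1$. The componentwise action of $\nabla_1$ makes it a connection on $L_1$. For $V\in\Conn(L_1)$, the relative cohomology of $V\otimes\chi$ is $V\otimes\cH$. If $(v_1,\ldots,v_r)$ is a cocycle for $V\otimes\chi$ over $k$, then $\nabla_1v_j=\nabla_jv_1$, so the class of $(v_2,\ldots,v_r)$ in $V\otimes\cH$ is horizontal. This defines a map
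\[
\rho_V\colon H^1(R,V\otimes\chi)\to\Hom(V^\vee,\cH),
\]
natural in $V$.

We claim that $\rho_\one$ is injective. A class in its kernel has a representative $(v_1,0,\ldots,0)$, and then $\nabla_jv_1=0$ for $j\geq2$. If $v_1\neq0$, write $\nabla_1v_1=av_1$ with $a\in L$. Since the $\nabla_i$ commute, $\partial_ja=0$ for $j\geq2$. So $a\in L_1$ and $\chi=[a\,dt_1]\in P(L_1)$, contrary to our assumption. This proves the claim.

The image of $e_n'$ in $H^1(R,\chi)$ is non-zero, because it maps to $e$. Hence the morphism $\rho_{Q_n}(e_n')\colon Q_n^\vee\to\cH$ is non-zero on $\one\subseteq Q_n^\vee$, and so it is injective. We obtain $\dim_{L_1}\cH\geq n$ for all $n$, a contradiction.
\end{proof}

\section{Additive maps that preserve pencils}\label{sec: additive}

\subsection{The setting}

In this section, $A$ is a commutative $k$-algebra, $L$ is a function field, and $\f\colon A\to P(L)$ is an additive map with $\f(k)=0$. We make two assumptions.
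\begin{itemize}
\item[(P1)] For every $f\in A\smallsetminus k$, the class $\f(f)$ has infinite order, and there is a pencil $L_f$ in $L$ with $\f(k[f])\subseteq P(L_f)$.
\item[(P2)] There are $x,y\in A\smallsetminus k$ with $L_x\neq L_y$.
\end{itemize}
By Lemma \ref{lemma: two pencils} (ii), $L_f$ is the only pencil from which $\f(f)$ comes. In particular, $L_g=L_f$ for all $g\in k[f]\smallsetminus k$. We denote the curve of $L_f$ by $C_f$, and we call $x,y\in A\smallsetminus k$ \emph{independent} if $L_x\neq L_y$.

Let $x,y$ be independent and set $z_\lambda=x+\lambda y$ for $\lambda\in k^\times$. Then $z_\lambda\notin k$, and the pencils $L_x$, $L_y$ and $L_{z_\lambda}$, $\lambda\in k^\times$, are pairwise distinct. Indeed, otherwise both $\f(x)$ and $\f(y)$ would come from one pencil. So there are infinitely many pencils $L_f$, and for any two elements of $A\smallsetminus k$ there is a third that is independent of both. Our arguments exploit the relations
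\begin{equation}\label{eq: web}
\f(\mu x)+\f(\mu\lambda y)=\f(\mu z_\lambda),\qquad\lambda,\mu\in k^\times,
\end{equation}
and the fact that $k$ has infinite dimension over $\Q$.

\subsection{Reduction to exact forms}

\begin{lemma}\label{lemma: rational residues}
For $x\in A\smallsetminus k$, all residues of $\f(x)$ on $C_x$ lie in $\Q/\Z$.
\end{lemma}
\begin{proof}
In this proof we read residues in $k/\Q$. Suppose that, for some $a\in C_x$, the $\Q$-linear map
\[
\rho\colon k\to k/\Q,\qquad\mu\mapsto\res_a\f(\mu x)
\]
is non-zero. Let $y$ be independent of $x$. For $\lambda\in k^\times$, choose a divisorial valuation $v$ over $a$ that is trivial on $L_{z_\lambda}$ (Lemma \ref{lemma: two pencils}). Apply $\res_v$ to (\ref{eq: web}). As $\rho\neq0$, the valuation $v$ is not trivial on $L_y$, so it lies over a point $b_\lambda\in C_y$. We find a $q_\lambda\in\Q^\times$ with
\[
\res_{b_\lambda}\f(\nu y)=q_\lambda\,\rho(\nu/\lambda)\quad\text{for all }\nu\in k.
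\]
If $b_\lambda=b_{\lambda'}$, then $\rho$ vanishes on $(q_\lambda/\lambda-q_{\lambda'}/\lambda')k$, and so $\lambda/\lambda'\in\Q$. Since $\ker\rho$ is a proper $\Q$-subspace of $k$, there are infinitely many $\lambda$, pairwise not proportional over $\Q$, with $\rho(1/\lambda)\neq0$. Taking $\nu=1$, we see that $\f(y)$ has a non-zero residue at infinitely many points, which is absurd.
\end{proof}

Fix a smooth projective model $Z$ of $L$ and let $J$ be its Picard variety. Let $J_f$ be the Jacobian of $C_f$ and let $\iota_f\colon J_f\to J$ be given by pull-back. (If $C_f$ has positive genus, the rational map $Z\dashrightarrow C_f$ is a morphism. Otherwise $J_f=0$.) For independent $x$ and $y$, the regular forms on $C_x$ and on $C_y$ are linearly independent on $Z$. So the Albanese variety of $Z$ maps onto $J_x\times J_y$. Dually, $(\iota_x,\iota_y)\colon J_x\times J_y\to J$ has finite kernel.

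\begin{lemma}\label{lemma: abelian varieties}
Let $T$ be an additive functor from abelian varieties over $k$ to $\Q$-vector spaces, and let $\theta\colon A\to T(J)$ be an additive map. If $\theta(f)$ lies in the image of $T(\iota_f)$ for every $f\in A\smallsetminus k$, then $\theta(f)=0$ for every $f\in A\smallsetminus k$.
\end{lemma}
\begin{proof}
Let $y\in A\smallsetminus k$ and let $x$ be independent of $y$. By Poincar\'e's reducibility theorem, for every $\lambda\in k^\times$ there is an $r_\lambda\in\End(J)\otimes\Q$ with $r_\lambda\iota_y=\iota_y$ and $r_\lambda\iota_{z_\lambda}=0$. Applying $T(r_\lambda)$ to $\theta(\mu x)+\theta(\mu\lambda y)=\theta(\mu z_\lambda)$ gives
\[
\theta(\mu\lambda y)=-T(r_\lambda)\theta(\mu x)\quad\text{for all }\mu\in k^\times.
\]
Choose $\Q$-linearly independent $\lambda_1,\ldots,\lambda_m\in k$ with $m>\dim_\Q\End(J)\otimes\Q$. There is a non-trivial relation $\sum n_ir_{\lambda_i}=0$ with $n_i\in\Z$. Then $\lambda=\sum n_i\lambda_i$ is non-zero, and $\theta(\mu\lambda y)=0$ for all $\mu\in k^\times$. Now take $\mu=1/\lambda$.
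\end{proof}

\begin{prop}\label{prop: exact}
There is an additive map $\de\colon A\to dL\subseteq\Omega_L$ with $\de(k)=0$ such that $\f(f)-[\de(f)]$ is torsion for all $f\in A$. For $f\notin k$, we have $\de(f)=d\gamma(f)$ with $\gamma(f)\in L_f\smallsetminus k$.
\end{prop}
\begin{proof}
For $f\notin k$ write $\f(f)=[\omega]$ with $\omega\in\Omega_{L_f}$. By Lemma \ref{lemma: rational residues} and the residue theorem, the residues of $\omega$ form a $\Q$-divisor $\Delta$ of degree zero on $C_f$. Its pull-back to $Z$ is the residue divisor of $\omega$ on $Z$. The class $\theta(f)\in\Pic(Z)\otimes\Q$ of the latter only depends on $\f(f)\in P(L)$. So $\theta$, extended by zero on $k$, is additive. Moreover, $\theta(f)$ lies in the image of $J_f(k)\otimes\Q\to J(k)\otimes\Q$. Lemma \ref{lemma: abelian varieties}, for the functor $B\mapsto B(k)\otimes\Q$, shows that $\theta(f)=0$. As $\iota_f$ has finite kernel, $N\Delta$ is the divisor of some $u\in L_f^\times$ for some $N\geq1$.

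The form $\de(f)=\omega-\frac1N\dlog u\in\Omega_{L_f}$ has no residues, and $\f(f)-[\de(f)]$ is torsion. A closed form that has no residues on $Z$ and whose class in $P(L)$ is torsion must be zero. Hence $\de$, extended by zero on $k$, is well defined and additive.

By (F2), the class of $\de(f)$ in $H^1(L,\one)$ lies in the subspace $H^1(Z,\one)$, and in fact in the image of $H^1(C_f,\one)$. Consider the functor $T(B)=H^1(B^\vee,\one)$, where $B^\vee$ is the dual abelian variety. Then $T(J)=H^1(Z,\one)$, and $T(\iota_f)$ is the pull-back from $C_f$. So Lemma \ref{lemma: abelian varieties} shows that $\de(f)=d\gamma(f)$ for some $\gamma(f)\in L$. Since $d\gamma(f)\in\Omega_{L_f}$, we have $\gamma(f)\in L_f$. Finally, $\de(f)\neq0$ because $\f(f)$ has infinite order.
\end{proof}

\subsection{The Leibniz rule}

\begin{prop}\label{prop: Leibniz}
There is a ring homomorphism $\beta\colon A\to L$ with $\beta(k)\subseteq k$ such that
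\begin{equation}\label{eq: Leibniz}
\de(fg)=\beta(f)\de(g)+\beta(g)\de(f)\quad\text{for all }f,g\in A.
\end{equation}
Either $\beta(A)\subseteq k$, or $\de=c\,d\beta$ for some $c\in k^\times$.
\end{prop}
\begin{proof}
We begin with an observation. Let $\epsilon\colon A\to\Omega_L$ be an additive map with $\epsilon(k)=0$ and $\epsilon(f)\in\Omega_{L_f}$ for $f\notin k$. Then $\epsilon=\kappa\de$ for some $\kappa\in k$. Indeed, write $\epsilon(f)=\kappa_f\de(f)$ with $\kappa_f\in L_f$. For independent $x,y$ we have
\[
\kappa_x\de(x)+\kappa_y\de(y)=\kappa_{x+y}(\de(x)+\de(y)),
\]
so $\kappa_x=\kappa_y\in L_x\cap L_y=k$. As any two elements of $A\smallsetminus k$ are independent of a third, $\kappa_f$ does not depend on $f$.

For $\mu\in k$, apply this to $\epsilon(f)=\de(\mu f)$. We obtain $\beta(\mu)\in k$ with $\de(\mu f)=\beta(\mu)\de(f)$ for all $f$. Clearly $\beta$ is a ring homomorphism on $k$. For $f\notin k$, define $\beta(f)\in L_f$ by
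\begin{equation}\label{eq: square}
\de(f^2)=2\beta(f)\de(f).
\end{equation}
This identity also holds, trivially, for $f\in k$.

We show that $\beta$ is additive. Expanding $\de((f+\mu)^2)$ gives $\beta(f+\mu)=\beta(f)+\beta(\mu)$ for $f\notin k$ and $\mu\in k$. Next let $x,y$ be independent. We have $\de((x+ny)^2)\wedge\de(x+ny)=0$ for all $n\in\Z$. The coefficients of $n$ and $n^2$ give
\[
(\de(xy)-\beta(x)\de(y))\wedge\de(x)=0,\qquad(\de(xy)-\beta(y)\de(x))\wedge\de(y)=0.
\]
Thus $\de(xy)-\beta(x)\de(y)-\beta(y)\de(x)$ is proportional to both $\de(x)$ and $\de(y)$, and hence zero. It follows that $\de((x+y)^2)=2(\beta(x)+\beta(y))\de(x+y)$, that is, $\beta(x+y)=\beta(x)+\beta(y)$. Finally, let $f,g\notin k$ with $L_f=L_g$, and choose $z$ independent of $f$. Then $f+g$ lies in $k$ or is independent of $z$, and $g+z$ is independent of $f$. By the cases already treated,
\[
\beta(f+g)+\beta(z)=\beta(f+g+z)=\beta(f)+\beta(g)+\beta(z).
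\]
So $\beta$ is additive, and (\ref{eq: Leibniz}) follows from (\ref{eq: square}) by polarization.

Expanding $\de((fg)h)=\de(f(gh))$ by means of (\ref{eq: Leibniz}), we find
\[
(\beta(fg)-\beta(f)\beta(g))\,\de(h)=(\beta(gh)-\beta(g)\beta(h))\,\de(f).
\]
If $f\notin k$, we may take $h$ independent of $f$, and then $\beta(fg)=\beta(f)\beta(g)$. Thus $\beta$ is a ring homomorphism. The initial observation, applied to $\epsilon=d\beta$, yields $d\beta=\kappa\de$ with $\kappa\in k$. If $\kappa=0$, then $\beta(A)\subseteq k$. Otherwise take $c=1/\kappa$.
\end{proof}

\subsection{Removing the torsion}

Call $f\in A\smallsetminus k$ \emph{primitive} if $L_f=k(\gamma(f))$. We recall the lemma of Zariski and Matsusaka (\cite[Section 10.5]{FJ}): if $g,h\in L$ are algebraically independent over $k$, then $k(g+sh)$ is algebraically closed in $L$ for all but finitely many $s\in k$. For independent $x,y$, the elements $\gamma(z_\lambda)$ and $\gamma(x)+\beta(\lambda)\gamma(y)$ differ by a constant, and $\beta$ is injective on $k$. So $z_\lambda$ is primitive for all but finitely many $\lambda$.

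\begin{lemma}\label{lemma: torsion}
Let $x$ be primitive, let $y$ be independent of $x$, and let $L'$ be the pencil containing $\gamma(x)+s\gamma(y)$ for some $s\in k^\times$. Let $\tau_1,\tau_2,\tau_3$ be homomorphisms from a divisible abelian group to the torsion subgroups of $P(L_x)$, $P(L_y)$ and $P(L')$, respectively. If $\tau_1+\tau_2=\tau_3$, then $\tau_1=0$.
\end{lemma}
\begin{proof}
Set $g=\gamma(x)$ and $h=\gamma(y)$. For $a\in k$, choose a divisorial valuation $v$ over the point $g=a$ of $C_x$ that is trivial on $L_y$. The image of $g+sh$ in the residue field of $v$ is $a+sh$, which is transcendental over $k$. So $v$ is also trivial on $L'$. Applying $\res_v$, we find that $m\res_a\tau_1=0$ for some $m\geq1$. By divisibility, $\res_a\tau_1=0$. A torsion element of $P(k(g))$ has the form $[\sum_aq_a\dlog(g-a)]$ with $q_a\in\Q$, and it is zero if all $q_a$ are integers. Hence $\tau_1=0$.
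\end{proof}

\begin{theo}\label{theo: additive}
Under the assumptions {\rm(P1)} and {\rm(P2)}, we have $\f(f)=[\de(f)]$ for all $f\in A$. Consequently, either $\beta(A)\subseteq k$, or there is a $c\in k^\times$ with $\f(f)=E(c\,\beta(f))$ for all $f\in A$.
\end{theo}
\begin{proof}
Set $\tau(f)=\f(f)-[\de(f)]$. Let $x$ be primitive and $y$ independent of $x$. Lemma \ref{lemma: torsion}, applied to the maps that send $\mu\in k$ to $\tau(\mu x)$, $\tau(\mu y)$ and $\tau(\mu(x+y))$, shows that $\tau(kx)=0$. Now let $y\in A\smallsetminus k$ be arbitrary and let $x$ be independent of $y$. Then $y=(z_\lambda-z_{\lambda'})/(\lambda-\lambda')$ with $z_\lambda$ and $z_{\lambda'}$ primitive, and so $\tau(y)=0$. The last statement follows from Proposition \ref{prop: Leibniz}.
\end{proof}

\section{The reconstruction theorems}

In this section, $X$ and $Y$ are both varieties or both function fields. We denote their function fields by $K$ and $L$, and we set $A=\cO(X)$.

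\subsection{Open functors}

\begin{defi}
A $k$-linear exact tensor functor $F\colon\Conn^\tr(X)\to\Conn^\tr(Y)$ is \emph{open} if
\begin{enumerate}
\item the map $H^1(X,\chi)\to H^1(Y,F\chi)$ is injective for every $\chi\in P(X)$, and
\item the map $P(X)\to P(Y)$ has finite kernel.
\end{enumerate}
\end{defi}

A $k$-linear tensor equivalence is open. More generally, let $\psi\colon\pi(Y)\to\pi(X)$ or $\psi\colon\pi^\tr(Y)\to\pi^\tr(X)$ be a homomorphism whose image $H$ has finite index. Then pull-back along $\psi$ is an open functor. Indeed, (i) holds because an $H$-invariant splitting can be averaged over the cosets of $H$. Condition (ii) holds because $H$ contains a closed normal subgroup of finite index.

Let $F$ be an open functor. It takes affine extensions to affine extensions. If $e$ lifts along $M$, then $F(e)$ lifts along $F(M)$. We consider the additive map
\[
\f\colon A\to P(Y)\subseteq P(L),\qquad\f(f)=F(E(f)).
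\]
For a non-constant $p\in k[t]$, the operator $u\mapsto u'+p'u$ on $k[t]$ raises degrees by exactly $\deg p-1$. Therefore
\begin{equation}\label{eq: dimension}
\dim H^1(\A^1,E(p))=\deg p-1.
\end{equation}
Let $M_0$ be the affine extension of $\one$ by $E(t^2)$ on $\A^1$ with class $dt$. For $f\in A\smallsetminus k$, the pull-back $M_f=f^*M_0$ is an affine extension on $X$ by Lemma \ref{lemma: uniserial}. By Corollary \ref{cor: affine from pencil}, $F(M_f)$ comes from a unique pencil $L_f$ in $L$.

\begin{lemma}\label{lemma: P1}
The map $\f$ satisfies {\rm(P1)} with these pencils $L_f$. If $X=K$ is a function field, then also $F([q\dlog f])\in P(L_f)$ for all $f\in K\smallsetminus k$ and $q\in\Q$.
\end{lemma}
\begin{proof}
Let $f\in A\smallsetminus k$. As $E(f)$ has infinite order, so does $\f(f)$. Let $W$ be an open subset of $\A^1$ containing the image of $f$, let $\chi_0\in P(W)$, and assume that $H^1(W,\chi_0)$ contains a non-zero class $e_0$. This class lifts along $M_0$ by (F4), and $f^*e_0\neq0$ by (F2) and Lemma \ref{lemma: field extension}. So $F(f^*e_0)$ is non-zero, also on $L$, and lifts along $F(M_f)$. By Proposition \ref{prop: criterion}, we have $F(f^*\chi_0)\in P(L_f)$.

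By (\ref{eq: dimension}), this applies to $W=\A^1$ and $\chi_0=E(p)$ with $\deg p\geq2$. Every polynomial is a difference of two such $p$, so $\f(k[f])\subseteq P(L_f)$. If $X=K$, it also applies to $W=\A^1\smallsetminus\{0,1\}$ and $\chi_0=[q\dlog t]$, because the class of $dt/(t-1)$ has a non-zero residue at $t=1$.
\end{proof}

\subsection{Homomorphisms}

We first record the uniqueness statement, which will be used several times.

\begin{lemma}\label{lemma: unique}
Assume that $A\neq k$. Let $\alpha,\tilde\alpha\colon A\to L$ be ring homomorphisms and let $c,\tilde c\in k^\times$. If $E(c\,\alpha(f))=E(\tilde c\,\tilde\alpha(f))\neq0$ for all $f\in A\smallsetminus k$, then $\alpha=\tilde\alpha$ and $c=\tilde c$.
\end{lemma}
\begin{proof}
We have $c\,d\alpha(f)=\tilde c\,d\tilde\alpha(f)\neq0$ for all $f\notin k$. Dividing the identity for $f^2$ by the identity for $f$ gives $\alpha(f)=\tilde\alpha(f)$. By additivity $\alpha=\tilde\alpha$, and then $c=\tilde c$.
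\end{proof}

\begin{theo}\label{theo: hom}
Let $F\colon\Conn^\tr(X)\to\Conn^\tr(Y)$ be an open functor. Assume that the connections $F(E(f))$, $f\in\cO(X)$, do not all come from a single subfield of $L$ of transcendence degree at most one. Then there are a unique injective ring homomorphism $\alpha\colon\cO(X)\to\cO(Y)$ with $\alpha(k)\subseteq k$ and a unique $c\in k^\times$ such that
\begin{equation}\label{eq: main}
F(E(f))=E(c\,\alpha(f))\quad\text{for all }f\in\cO(X).
\end{equation}
\end{theo}
\begin{proof}
By Lemma \ref{lemma: P1} and the assumption, $\f$ satisfies (P1) and (P2). We use the notation of Section \ref{sec: additive}. Suppose first that $\beta(A)\not\subseteq k$. By Theorem \ref{theo: additive}, (\ref{eq: main}) holds with $\alpha=\beta$. As $E(c\,\alpha(f))\in P(Y)$, we have $\alpha(f)\in\cO(Y)$. The map $\alpha$ is injective because $d\alpha(f)\neq0$ for $f\notin k$. Uniqueness follows from Lemma \ref{lemma: unique}.

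It remains to exclude that $\beta(A)\subseteq k$. Suppose that this holds, and fix a primitive $x\in A$ and a $y$ independent of $x$.

Assume that $X$ and $Y$ are function fields. Then $\beta(x),\beta(y)\in k^\times$. By (\ref{eq: Leibniz}), $xy\notin k$ and $L_{xy}$ is the pencil containing $\gamma(x)+s\gamma(y)$, where $s=\beta(x)/\beta(y)$. By Lemma \ref{lemma: P1}, we can apply Lemma \ref{lemma: torsion} to the maps that send $q\in\Q$ to
\[
F([q\dlog x]),\qquad F([q\dlog y]),\qquad F([q\dlog(xy)]).
\]
So $F$ kills all classes $[q\dlog x]$. Their residues along a zero of $x$ show that these classes form an infinite group. This contradicts the openness of $F$.

Now assume that $X$ and $Y$ are varieties. Replacing $x$ by $x+1$ if necessary, we may assume that $\beta(x)\neq0$. Set $g=\gamma(x)$. Then $L_x=k(g)$, and $g\in\cO(Y)$ because $E(g)=\f(x)\in P(Y)$. By (\ref{eq: Leibniz}) we have $F(E(x^n))=E(c_ng)$ with $c_n=n\beta(x)^{n-1}\in k^\times$. From (\ref{eq: dimension}), Lemma \ref{lemma: field extension} and the openness of $F$, we obtain
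\begin{equation}\label{eq: growth}
\dim H^1(Y,E(c_ng))\geq n-1\quad\text{for all }n\geq1.
\end{equation}
On the other hand, a non-zero class $e\in H^1(Y,E(c_ng))$ defines an affine extension. By Corollary \ref{cor: affine from pencil} and Lemma \ref{lemma: two pencils} (ii), $e$ lies in $H^1(k(g),E(c_ng))$. As $H^1(\A^1,E(c_nt))=0$, (F2) shows that $e$ is determined by its residues at the points $a\in\A^1$, each of which lies in a one-dimensional space. If $a\in g(Y)$, then a prime divisor of $Y$ lies over $a$, and so $\res_a(e)=0$ by (F2). Hence $\dim H^1(Y,E(c_ng))$ is at most the cardinality of the finite set $\A^1\smallsetminus g(Y)$. This contradicts (\ref{eq: growth}).
\end{proof}

\subsection{Isomorphisms}

For an equivalence, the assumption of Theorem \ref{theo: hom} holds automatically. The following statement contains Theorem A and does not require the varieties to be affine.

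\begin{theo}\label{theo: isom}
Let $F\colon\Conn^\tr(X)\to\Conn^\tr(Y)$ be a $k$-linear tensor equivalence. Assume that $\cO(X)$ contains two elements that are algebraically independent over $k$. Then there are a unique ring isomorphism $\alpha\colon\cO(X)\to\cO(Y)$ with $\alpha(k)=k$ and a unique $c\in k^\times$ such that $F(E(f))=E(c\,\alpha(f))$ for all $f\in\cO(X)$.
\end{theo}
\begin{proof}
Let $x,y\in A$ be algebraically independent. The main point is to show that $L_x\neq L_y$. Suppose that $L_x=L_y=L_1$. Set $M=F(M_x)$, $\chi_1=\f(x^2)$ and $\chi_2=\f(y^2)$, and let $e\in H^1(Y,\chi_2)$ be the class of $F(M_y)$. All of these come from $L_1$. We claim that $e$ lifts along $M$ on $Y$.

If $Y=L$, the claim holds because $e$ lifts along $M$ already on $L_1$. So let $Y$ be a variety. Let $C$ be the set of points of $C_1$ over which there lies a prime divisor of $Y$. It contains the image of the dominant rational map $Y\dashrightarrow C_1$, and so it is open. Let $a\in C$, and let $D$ be a prime divisor of $Y$ over $a$, with ramification index $m$. For $f\in\{x^2,y^2\}$, write $\f(f/m)=[\omega]$ with $\omega\in\Omega_{L_1}$. Since $[\omega]\in P(Y)$, the form $\omega$ has at most a simple pole along $D$, with integral residue. So $m\omega$ has at most a simple pole at $a$, with integral residue. As $\f(f)=[m\omega]$, it follows that $\chi_1,\chi_2\in P(C)$. By (F2), the class of $M$ and the class $e$ have no residues at the points of $C$. So they are also defined on $C$.

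Since $\chi_1\neq0$, the curve $C$ is not $\mathbb P^1$. If $C$ is affine, then the functions in $\cO(C)$ have no poles along prime divisors of $Y$. If $C$ is projective, then it has positive genus. In both cases $Y\dashrightarrow C$ is a morphism. The obstruction to lifting $e$ to $H^1(C,\Sym^nM\otimes\chi_2)$ lies in $H^2(C,V)$, where $V$ has the composition factors
\[
i\chi_1+\chi_2=\f(ix^2+y^2)\neq0,\qquad 1\leq i\leq n.
\]
This group vanishes by (F4). Pulling back to $Y$ and using (F1) and (F2), we obtain the claim.

Applying a quasi-inverse $F^{-1}$, we see that the class of $M_y$ in $H^1(X,E(y^2))$ lifts along $M_x$. By Proposition \ref{prop: criterion}, applied in $K$, the character $E(y^2)$ comes from the pencil of $K$ containing $x$. It also comes from the pencil containing $y$, and it has infinite order. This contradicts Lemma \ref{lemma: two pencils} (ii). Hence $L_x\neq L_y$.

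Theorem \ref{theo: hom} now yields a pair $(\alpha,c)$. The elements $\alpha(x),\alpha(y)\in\cO(Y)$ are non-constant and lie in distinct pencils, so they are algebraically independent. Therefore the same reasoning applies to $F^{-1}$ and yields a pair $(\alpha',c')$. For all $f\in A$ we have
\[
E(f)=F^{-1}F(E(f))=E\big(c'\alpha'(c)\cdot\alpha'\alpha(f)\big).
\]
By Lemma \ref{lemma: unique}, $\alpha'\alpha$ is the identity. By symmetry, so is $\alpha\alpha'$.
\end{proof}

A $k$-linear tensor equivalence $\Conn(X)\to\Conn(Y)$ restricts to the trigonalizable connections, so the theorem also applies to isomorphisms $\pi(Y)\to\pi(X)$.

\begin{cor}
Let $n\geq2$.
\begin{enumerate}
\item A normal affine $k$-variety of dimension $n$, possibly singular, is determined as a scheme by the group $\pi^\tr$ of its smooth locus.
\item A smooth affine variety $Y$ is isomorphic to $\A^n$ over $k$ if and only if $\pi^\tr(Y)\cong\pi^\tr(\A^n)$.
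\item A function field $L$ is isomorphic to $k(x_1,\ldots,x_n)$ over $k$ if and only if $\pi^\tr(L)\cong\pi^\tr(k(x_1,\ldots,x_n))$.
\end{enumerate}
\end{cor}
\begin{proof}
A normal variety and its smooth locus have the same ring of global functions, which gives (i). For (ii) and (iii), note that $\alpha(k)=k$. So $\alpha(x_1),\ldots,\alpha(x_n)$ are algebraically independent generators over $k$.
\end{proof}

\subsection{Finite covers and arbitrary constants}

The isomorphism $\alpha$ was extracted from the connections $E(f)$. The next corollary shows that it also accounts for the classical Galois theory.

\begin{cor}
Let $X$ and $Y$ be affine varieties or function fields with $\operatorname{trdeg}_kK\geq2$, and let $F\colon\Conn(X)\to\Conn(Y)$ be a $k$-linear tensor equivalence. On finite \'etale algebras, $F$ is isomorphic to base change along $\alpha$. In other words, the outer isomorphism of \'etale fundamental groups induced by $F$ is the one induced by $\alpha$.
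\end{cor}
\begin{proof}
Finite \'etale $\cO(X)$-algebras, with their unique connections, are exactly the commutative algebras in $\Conn(X)$ with non-degenerate trace form. So $F$ takes a connected finite \'etale algebra $A'$ over $\cO(X)$ to a connected finite \'etale algebra $B'$ over $\cO(Y)$. Connections on $\operatorname{Spec}A'$ are the same as $A'$-modules in $\Conn(X)$. Thus $F$ induces a $k$-linear tensor equivalence $\Conn(\operatorname{Spec}A')\to\Conn(\operatorname{Spec}B')$, and these equivalences commute with pull-backs. Theorem \ref{theo: isom} gives isomorphisms $\alpha_{A'}\colon A'\to B'$. By Lemma \ref{lemma: unique}, they extend $\alpha$ and are natural in $A'$.
\end{proof}

In the last statement we drop the assumption that the constants are algebraically closed.

\begin{cor}\label{cor: constants}
Let $k_0$ and $l_0$ be fields of characteristic zero. Let $X/k_0$ and $Y/l_0$ both be geometrically connected smooth affine schemes of finite type, or both be finitely generated regular field extensions. Assume that $X$ has dimension, respectively transcendence degree, at least two.
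\begin{enumerate}
\item The tensor categories $\Conn(X/k_0)$ and $\Conn(Y/l_0)$ are equivalent if and only if there is a ring isomorphism $\cO(X)\to\cO(Y)$ that maps $k_0$ onto $l_0$.
\item If $k_0=l_0$ is a number field, then there is a $k_0$-linear tensor equivalence between these categories if and only if $X$ and $Y$ are isomorphic over $k_0$.
\end{enumerate}
\end{cor}
\begin{proof}
In both parts, an isomorphism clearly induces an equivalence. Conversely, let $F$ be a tensor equivalence. It induces an isomorphism $k_0=\End(\one)\to\End(\one)=l_0$, which we use to identify the two fields. Then $F$ is $k_0$-linear. Let $k$ be an algebraic closure of $k_0$ and set $G=\operatorname{Gal}(k/k_0)$. For a finite extension $k'/k_0$, connections on $X_{k'}$ are the same as $k'$-modules in $\Conn(X/k_0)$. Passing to the limit, we obtain a $k$-linear tensor equivalence $\Conn(X_k)\to\Conn(Y_k)$ that commutes with twisting by $G$. Let $(\alpha,c)$ be the pair attached to it by Theorem \ref{theo: isom}.

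For $g\in G$, the twist of $E(f)$ by $g$ is $E(gf)$. Hence $E(c\,\alpha(gf))=E(g(c)\,g(\alpha(f)))$ for all $f\in\cO(X_k)$. By Lemma \ref{lemma: unique}, $\alpha$ commutes with $g$. So $\alpha$ restricts to an isomorphism $\cO(X)\to\cO(Y)$ between the rings of invariants, with $\alpha(k_0)=k_0$. This proves (i).

For (ii), it remains to show that $\alpha$ fixes $k_0$ pointwise. As $\alpha|_k$ commutes with $G$, it maps every finite extension of $k_0$ in $k$ onto itself. Let $a\in k_0$ and $b=\alpha(a)$. Then $k_0(\sqrt{a+n})=k_0(\sqrt{b+n})$ for all $n\in\Z$. So $(a+n)(b+n)$ is a square in $k_0$ for all $n\in\Z$. If $a\neq b$, the polynomial $s^2-(a+t)(b+t)$ is irreducible over $k_0(t)$. By Hilbert's irreducibility theorem (\cite[Chapters 12 and 13]{FJ}), it remains irreducible over $k_0$ for infinitely many values $t\in\Z$, a contradiction. Therefore $a=b$.
\end{proof}

\end{document}
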